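\documentclass[12pt,reqno]{amsproc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[left=3.2cm,right=3.2cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newtheorem{oldassertion}{Theorem}
\renewcommand{\theoldassertion}{\Alph{oldassertion}}
\newtheorem{oldlemma}{Lemma}
\renewcommand{\theoldlemma}{\Alph{oldlemma}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{FEJ\'ER POLYNOMIALS WITH AN ARBITRARY DENSE SPECTRUM}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every set $A\subset\{1,\dots,N\}$ with $\log|A|$ much larger than $(\log N)^{2/3}$ carries a bounded trigonometric polynomial whose coefficients change sign only once and have a large sum of moduli. For the values of a polynomial this effect is known from estimates of Weyl sums; here no arithmetic structure is assumed. In particular, Fej\'er's example of a divergent Fourier series can be built on any sequence of polynomial growth. On the other hand, we construct sets with $\log|A|\gg(\log N/\log\log N)^{1/2}$ which carry no such polynomials.
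\end{abstract}

{\bf Key words.} Sine series, Fej\'er polynomials, spectra of uniform convergence, large values of exponential sums, entropy.

\section{Introduction}

Put $e(y)=e^{2\pi iy}$ and let $\|\cdot\|$ be the uniform norm on $\mathbb{R}/\mathbb{Z}$. For a set $A$ of integers we consider the trigonometric polynomials
\begin{align}\label{fejer}
P(x)=\sum_{n\in A}c_ne(nx),\qquad (n-t)c_n\geq 0\ \text{ for some } t\in\mathbb{R}\setminus\mathbb{Z}.
\end{align}
Their coefficients are real and change sign at most once. We call them {\it Fej\'er polynomials}, after the building blocks of Fej\'er's continuous function with a divergent Fourier series. Let
$$F(A):=\sup\frac{\sum|c_n|}{\|P\|}$$
over all nonzero polynomials \eqref{fejer}. Without a change of sign the ratio equals $1$. We ask for which spectra a single change of sign can make it large.

A sine sum with nonnegative coefficients is, up to the factor $2i$, a Fej\'er polynomial with the change of sign at the origin. For the full spectrum such sums are governed by a classical result \cite{CJ}.

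\begin{oldassertion}(Chaundy, Jolliffe, 1916) Let $c_k\searrow0$. The series $\sum c_k\sin kx$ converges uniformly if and only if $kc_k\to0$.
\end{oldassertion}

For power spectra the answer depends on arithmetic \cite{Og}; noninteger powers are treated in \cite{Og} and \cite{G1}.

\begin{oldassertion}\label{B}(Oganesyan, 2020) Let $c_k\searrow0$ and $\alpha\in\mathbb{N}$. For odd $\alpha$ the condition $kc_k\to0$ implies that $\sum c_k\sin k^{\alpha}x$ converges uniformly on $\mathbb{R}$. For even $\alpha$, convergence at $\pi/2$ already implies $\sum c_k<\infty$.
\end{oldassertion}

The obstruction for even powers disappears when the place of the change of sign may be chosen. This follows from \cite{AO}.

\begin{oldassertion}\label{C}(Arkhipov, Oskolkov, 1987) The sums $\sum_{1\leq|k|\leq m}k^{-1}e(h(k))$, where $h$ is a real polynomial, are bounded by a constant depending only on the degree of $h$.
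\end{oldassertion}

Indeed, if $f$ is an integer polynomial increasing on $\mathbb{N}$, then
$$\sum_{1\leq|k|\leq m}k^{-1}e\big(f(m+1+k)x\big)$$
is a bounded Fej\'er polynomial with $\sum|c_n|\geq2\log m$. Thus $F(f(\mathbb{N}))=\infty$.

A set of integers is a {\it spectrum of uniform convergence} if every continuous function with spectrum in it has a uniformly convergent Fourier series. The question of how dense such a set can be goes back to Ul'yanov. An estimate of the type of Theorem \ref{C} was first used for it in \cite{Os}.

\begin{oldassertion}\label{D}(Oskolkov, 1986) The values of an integer polynomial of degree at least $2$, injective on $\mathbb{N}\cup\{0\}$, do not form a spectrum of uniform convergence.
\end{oldassertion}

Theorems \ref{B}--\ref{D} rest on estimates of Weyl sums. For general sets, Fournier and Pigno \cite{FP} showed that a spectrum of uniform convergence contains no parallelepipeds of large dimension, so its counting function is $O(N^{1-c})$ for some $c>0$. This says nothing about a sequence growing like $k^{10}$ or like $k^2$.

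Our main result is that Fej\'er polynomials exist because of density alone.

\begin{theorem}\label{thm1} There is an absolute constant $c>0$ such that for every $N\geq2$ and every nonempty $A\subset\{1,\dots,N\}$
$$F(A)\geq c\bigg(\frac{\log|A|}{(\log N)^{2/3}}\bigg)^{1/13}.$$
In particular, if $|A|\geq N^{\varepsilon}$, then $F(A)\geq c\,\varepsilon^{1/13}(\log N)^{1/39}$.
\end{theorem}

\begin{remark} The natural order of the integers enters the proof only through the definition of the two halves of a measure in Section \ref{s2}. Hence Theorem \ref{thm1} remains true if the sign is required to change only once with respect to any prescribed linear order on $A$.
\end{remark}

\begin{remark} Theorem \ref{thm1} also applies to non-harmonic spectra. Suppose that $0<\lambda_k\leq(k+1)^C$ and $\lambda_{k+1}-\lambda_k\geq(k+1)^{-C}$; for instance, $\lambda_k=k^{\alpha}$ with any $\alpha>0$. Let $M$ be large and $D=M^{C+1}$. The theorem gives a Fej\'er polynomial $P$ on the integers $\lfloor D\lambda_k\rfloor$, $k\leq M$, with $\|P\|\leq1$ and $\sum|c_k|=c'(\log M)^{1/39}$. Comparing with $P(x/D)$, we get $|\sum c_ke(\lambda_kx)|\leq2$ for $|x|\leq\sqrt M$.
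\end{remark}

Theorem \ref{thm1} says more than that the partial sum operators are unbounded. It shows that on a dense spectrum they cannot even be approximated, to within a fixed $\varepsilon<1/2$ at each frequency, by uniformly bounded multipliers. The next theorem shows that such an approximation is possible on sets far denser than lacunary ones.

\begin{theorem}\label{thm2} Let $0<\varepsilon<1/2$. For all large $N$ there is a set $A\subset\{1,\dots,N\}$ with
$$\log|A|\geq c(\varepsilon)\Big(\frac{\log N}{\log\log N}\Big)^{1/2}$$
such that for every $t$ and all complex $c_n$
\begin{align}\label{stable}
\bigg\|\sum_{n\in A,\;n<t}c_ne(nx)\bigg\|\leq\bigg\|\sum_{n\in A}c_ne(nx)\bigg\|+\varepsilon\sum_{n\in A}|c_n|.
\end{align}
Consequently, $F(A)\leq3/(1-2\varepsilon)$.
\end{theorem}

For infinite sequences the two theorems give the following.

\begin{corollary}\label{cor} Let $\Lambda=\{n_1<n_2<\dots\}$ denote a sequence of natural numbers.

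(a)\quad If $\liminf_{k\to\infty}\log n_k/(\log k)^{3/2}=0$, then $F(\Lambda)=\infty$. Moreover, some uniformly convergent sum of Fej\'er polynomials with successive spectra in $\Lambda$ has a Fourier series diverging unboundedly at $0$. In particular, $\Lambda$ is not a spectrum of uniform convergence.

(b)\quad There is $\Lambda$ with $\log n_k\ll(\log k)^2\log\log k$ for $k\geq3$ and $F(\Lambda)\leq31$.
\end{corollary}

\begin{remark} Our results fall short of a complete answer in two respects. They place the critical size of $\log|A|$ between $(\log N)^{1/2-o(1)}$ and $(\log N)^{2/3}$. We expect the exponent to be $1/2$, but we have not proved this. Also, for sets of power density we obtain only a small power of the logarithm, whereas Theorem \ref{C} gives the full logarithm for polynomial spectra. The exponent $1/13$ has not been optimized.
\end{remark}

Weyl's inequality says that a polynomial exponential sum is large only on a small, structured set of points. Our substitute is Lemma \ref{rank}. For the coefficients which maximize an $L^p$ norm, the characters at the points where the sum is large, and their products, lie close to a space of small dimension. This is similar in spirit to approximate duality in $\mathbb{F}_2^n$ (see \cite{BR}, \cite{DG}), but we use no theorem of Freiman type.

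The entropy argument of Section \ref{s4} follows a pattern known from lower bounds in communication complexity (average encoding and local transitions, see \cite{KNTZ}). In the proof of Theorem \ref{thm2}, attaching random vectors to dyadic intervals is an idea from the approximation of the triangular matrix by matrices of small rank \cite{ALSV}, \cite{KMR}. Encoding a vector by digits comes from the divergence constructions of Konyagin \cite{Ko} and Gabdullin \cite{G2}.

\section{Large values of exponential sums with extremal coefficients}\label{s2}

In Sections \ref{s2}--\ref{s5} the set $A$ is fixed, and all implied constants are absolute. Since $F(A)\geq1$, we may assume that $|A|\geq2$ and that $\delta$, defined by
$$L:=\log N,\qquad M:=|A|,\qquad \delta:=\big(L^{2/3}/\log M\big)^{1/13},$$
is smaller than a suitable absolute constant. As $\log M\leq L$, we have $\delta\geq L^{-1/39}$, so $L$ is large. Put
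$$s:=\lceil L^{1/3}\rceil,\qquad p:=2s,\qquad Q:=7N,\qquad \Gamma:=Q^{-1}\mathbb{Z}/\mathbb{Z}.$$
Then $p\delta^2\geq L^{11/39}$, and therefore
\begin{align}\label{par}
\log Q\leq2L,\qquad e^{-p\delta^2/4}\log Q\leq1,\qquad 2^{-p}\leq\delta^4.
\end{align}
The norm $\|\cdot\|_p$ of a function on $\Gamma$ refers to the uniform probability measure. For a measure $\sigma$ on $A$ we write $\widehat\sigma(\theta):=\sum\sigma(n)e(n\theta)$. The letter $H$ denotes Shannon entropy. We need a consequence of the data processing inequality, see \cite{KV}.

\begin{oldlemma}\label{KV} For independent random elements $X,Y,Z$ of $\Gamma$,
$$0\leq H(X+Y+Z)-H(X+Y)\leq H(X+Z)-H(X).$$
\end{oldlemma}

For a nonempty $B\subset A$ and $v\in\ell^2(B)$, let $f_v(y):=\sum_{n\in B}v_ne(ny)$. Define
$$\kappa(B):=\max_{\|v\|_2=1}\|f_v\|_p,\qquad h(B):=2\log\kappa(B).$$
Since $p$ is even, the maximum is attained at a vector $w$ with nonnegative entries. Fix one for each $B$. With $f:=f_w$ and $\kappa:=\kappa(B)$, define probability measures on $B$ and on $\Gamma$ by
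$$\sigma_B(n):=w_n^2,\qquad \mu(y):=\frac{|f(y)|^p}{Q\kappa^p}.$$
Sums weighted by $\mu$ are taken over the points where $f\neq0$. By the definition of $\kappa$,
\begin{align}\label{hyp}
\sum_y\mu(y)\Big|\frac{f_v(y)}{f(y)}\Big|^p\leq\|v\|_2^p.
\end{align}
The single point $y=0$ gives
\begin{align}\label{low}
\kappa\geq Q^{-1/p}\|w\|_1,\qquad h(A)\geq\log M-\frac{2\log Q}{p}\geq\frac12\log M,
\end{align}
where for the second bound we take equal coefficients.

\begin{lemma}\label{ext} For $n\in B$ and nonempty $B'\subset B$ we have
\begin{align}\label{euler}
\sum_y\mu(y)\frac{e(ny)}{f(y)}=w_n,\qquad h(B)+\log\sigma_B(B')\leq h(B')\leq h(B).
\end{align}
In particular, $\sigma_B(n)\leq e^{-h(B)}$.
\end{lemma}

\begin{proof} By \eqref{hyp}, the functional $v\mapsto\sum_y\mu(y)f_v(y)/f(y)$ has norm at most $1$ on $\ell^2(B)$. It equals $1$ at $w$, so it is the scalar product with $w$. This is the first assertion.

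Apply this functional to $v=w\mathbf{1}_{B'}$. H\"older's inequality gives
$$\sigma_B(B')\leq\frac{\|f_v\|_p}{\kappa(B)}\leq\frac{\kappa(B')}{\kappa(B)}\,\sigma_B(B')^{1/2}.$$
The inequality $h(B')\leq h(B)$ is obvious, and $h(\{n\})=0$.
\end{proof}

Cut $\sigma_B$ at its median, dividing an atom if necessary. We obtain $\sigma_B=\frac12(\sigma_B^0+\sigma_B^1)$, where the {\it halves} $\sigma_B^0,\sigma_B^1$ are probability measures and $\max\supp\sigma_B^0\leq\min\supp\sigma_B^1$. The role of the major arcs is played by
$$\Theta(B):=\big\{\theta\in\Gamma:\ |\widehat{\sigma_B^0}(\theta)|\geq2\delta\ \text{ or }\ |\widehat{\sigma_B^1}(\theta)|\geq2\delta\big\}.$$
Note that $0\in\Theta(B)$. The measure $\mu$ is almost invariant under translation by this set in the following sense.

\begin{lemma}\label{shift} Let $y$ and $\theta$ be independent, where $y$ has law $\mu$ and $\theta$ takes values in $\Theta(B)$. Then
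$$H(y+\theta)-H(y)\leq2p\log(4/\delta).$$
\end{lemma}

\begin{proof} For $i=0,1$ write $\sigma_B^i=2\varphi_i\sigma_B$ with $0\leq\varphi_i\leq1$, and put $f_i:=f_{\varphi_iw}$. Then $\|f_i\|_p\leq\kappa$.

Fix $\theta\in\Theta(B)$. Choose $i$ and a number $\zeta$ of modulus $1$ such that $\zeta\sum_n w_n^2\varphi_i(n)e(n\theta)\geq\delta$. The coefficients of the polynomial $f(y)-\delta\zeta f_i(y+\theta)$ are $w_n(1-\delta\zeta\varphi_i(n)e(n\theta))$. The sum of their squared moduli is at most $1-2\delta^2+\delta^2$.

On the set $Y_\theta:=\{y:|f_i(y+\theta)|<\delta|f(y)|/4\}$ this polynomial has modulus at least $(1-\delta^2/4)|f(y)|$. Hence \eqref{hyp} yields
$$\mu(Y_\theta)\leq\bigg(\frac{1-\delta^2}{(1-\delta^2/4)^2}\bigg)^{p/2}\leq\Big(1-\frac{\delta^2}2\Big)^{p/2}\leq e^{-p\delta^2/4}.$$

The measure
$$\overline\mu(z):=\frac1{3Q}\Big(\frac{|f_0(z)|^p}{\kappa^p}+\frac{|f_1(z)|^p}{\kappa^p}+1\Big)$$
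has mass at most $1$, so $H(y+\theta)\leq-\E\log\overline\mu(y+\theta)$. The ratio $\mu(y)/\overline\mu(y+\theta)$ is at most $3(4/\delta)^p$ outside $Y_\theta$, and at most $3Q$ everywhere. Therefore
$$H(y+\theta)-H(y)\leq\log3+p\log(4/\delta)+e^{-p\delta^2/4}\log Q,$$
and it remains to use \eqref{par}.
\end{proof}

\begin{lemma}\label{rank} Let $\nu$ be a probability measure on $\Theta(B)$ and let $\rho$ be its $s$-fold convolution. There is a subspace $W\subset L^2(\rho)$ of dimension at most $R$, where $\log R\ll\delta^{-5}L^{2/3}$, such that
$$\sum_n\sigma_B(n)\dist^2\big(e(n\,\cdot),W\big)\leq12\delta^4.$$
\end{lemma}

\begin{proof} Let $x$ and $y$ be independent with laws $\rho$ and $\mu$. Put $\mu':=\rho*\mu$ and $\ell(x,y):=\log\big(\mu(y)/\mu'(x+y)\big)$. By Lemmas \ref{KV} and \ref{shift},
$$\E\ell=H(x+y)-H(y)\leq2sp\log(4/\delta).$$
Also $\E e^{-\ell}\leq1$, so the negative part of $\ell$ has mean at most $1$. Define
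$$T:=\delta^{-4}\big(2sp\log(4/\delta)+1\big),\qquad Y_x:=\{y:\ell(x,y)>T\ \text{ or }\ |f(y)|<\kappa/2\}.$$
Markov's inequality and \eqref{par} give $\E\mu(Y_x)\leq\delta^4+2^{-p}\leq2\delta^4$.

Consider the vectors $a_x:=(w_ne(nx))_{n\in B}\in\ell^2(B)$. By \eqref{euler},
$$a_x(n)=\sum_y\mu(y)\frac{e(n(x+y))}{f(y)}.$$
Write $a_x=a_x'+a_x''$, where $a_x'$ collects the terms with $y\in Y_x$. Duality, H\"older's inequality and \eqref{hyp} give
$$\|a_x'\|_2=\sup_{\|v\|_2=1}\bigg|\sum_{y\in Y_x}\mu(y)\frac{f_v(y)}{f(y)}\bigg|\leq\mu(Y_x)^{1-1/p}\leq\mu(Y_x)^{1/2}.$$
In the other part we substitute $z=x+y$ and get
$$a_x''(n)=\sum_z\mu'(z)\gamma_x(z)e(nz),\qquad|\gamma_x(z)|\leq2e^T/\kappa.$$

Let $B^*:=\{n\in B:w_n\|w\|_1\geq\delta^4\}$. Then $|B^*|\leq\delta^{-4}\|w\|_1^2$ and $\sigma_B(B\setminus B^*)\leq\delta^4$. The operator
$$L^2(\mu')\to\ell^2(B^*),\qquad\gamma\mapsto\Big(\sum_z\mu'(z)\gamma(z)e(nz)\Big)_{n\in B^*},$$
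has Hilbert--Schmidt norm $|B^*|^{1/2}$. Put $R:=\lceil4e^{2T}Q^{2/p}\delta^{-8}\rceil$, so that $\log R\ll\delta^{-5}L^{2/3}$. Let $V\subset\ell^2(B^*)$ be spanned by the left singular vectors belonging to the $R$ largest singular values, or by all of them if there are fewer. The remaining singular values do not exceed $(|B^*|/R)^{1/2}$. By \eqref{low},
$$\dist(a_x''\mathbf{1}_{B^*},V)\leq\frac{2e^T}{\kappa}\Big(\frac{|B^*|}R\Big)^{1/2}\leq\delta^2.$$
Thus $\dist(a_x,V)\leq2\delta^2+\mu(Y_x)^{1/2}$, and $\E\dist^2(a_x,V)\leq12\delta^4$.

Let $\Pi$ be the orthogonal projection onto $V$. The functions $x\mapsto(\Pi a_x)(n)$, $n\in B$, span a space $W$ of dimension at most $R$. Finally,
$$\sum_nw_n^2\dist^2\big(e(n\,\cdot),W\big)\leq\E\|a_x-\Pi a_x\|_2^2\leq12\delta^4.\qedhere$$
\end{proof}

\section{Construction of the polynomial}

Fej\'er's polynomial is essentially a sum of averages over dyadic blocks which close in on the change of sign from both sides. We imitate this by passing repeatedly to a random half of the spectrum. A half of an extremal measure need not be extremal, so after each step we decompose it into extremal measures. The next lemma shows that this costs little.

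\begin{lemma}\label{split} For $i=0,1$ there is a convex combination $\sigma_B^i=\sum_l\pi_l\sigma_{B^{(l)}}$ with $B^{(l)}\subset\supp\sigma_B^i$ and
$$\sum_l\pi_lh(B^{(l)})\geq h(B)-1-\log2.$$
\end{lemma}

\begin{proof} Start with $\tau_1:=\sigma_B^i$. If $\tau_l\neq0$, let $B^{(l)}:=\supp\tau_l$, let $\pi_l>0$ be the largest number with $\pi_l\sigma_{B^{(l)}}\leq\tau_l$, and put $\tau_{l+1}:=\tau_l-\pi_l\sigma_{B^{(l)}}$. The support shrinks at each step, so the process ends with the zero measure.

Let $m_l$ be the mass of $\tau_l$. Since $\tau_l\leq2\sigma_B$, Lemma \ref{ext} gives $h(B^{(l)})\geq h(B)+\log(m_l/2)$. It remains to note that
$$\sum_l\pi_l\log m_l=\sum_l(m_l-m_{l+1})\log m_l\geq\int_0^1\log m\,dm=-1.\qedhere$$
\end{proof}

Put $J:=\lfloor(\log M)/16\rfloor$ and define random sets $A=B_0\supset B_1\supset\dots\supset B_J$. Given $B_j$, write $\sigma_j:=\sigma_{B_j}$ and $\sigma_j^i:=\sigma_{B_j}^i$. Choose $\varepsilon_j\in\{0,1\}$ uniformly at random. Then choose $B_{j+1}$ according to the decomposition of $\sigma_j^{\varepsilon_j}$ in Lemma \ref{split}.

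Let $\F_j$ be generated by $\varepsilon_0,B_1,\dots,\varepsilon_{j-1},B_j$. We call its atoms {\it histories at time $j$}. By construction
\begin{align}\label{mart}
\E(\sigma_{j+1}\mid\F_j,\varepsilon_j)=\sigma_j^{\varepsilon_j},\qquad\E(\sigma_{j+1}\mid\F_j)=\sigma_j.
\end{align}
Our random polynomial is built from the discarded halves:
$$P:=\sum_{j=0}^{J-1}P_j,\qquad P_j:=(-1)^{\varepsilon_j}\,\widehat{\sigma_j^{1-\varepsilon_j}}.$$

\begin{lemma}\label{mass} $P$ is always a Fej\'er polynomial with spectrum in $A$. With probability at least $1/2$, its coefficients satisfy $\sum|c_n|\geq J/2$.
\end{lemma}

\begin{proof} Take $n_0\in B_J$. The discarded upper halves are supported in $[n_0,\infty)$ and enter with the plus sign. The discarded lower halves are supported in $(-\infty,n_0]$ and enter with the minus sign. So \eqref{fejer} holds with $t=n_0+\frac12$ or $t=n_0-\frac12$, according to the sign of $c_{n_0}$. By Lemma \ref{ext},
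$$\sum_{n\neq n_0}|c_n|=J-\sum_j\sigma_j^{1-\varepsilon_j}(n_0)\geq J\big(1-2e^{-h(B_J)}\big).$$
The nonnegative variable $h(B_0)-h(B_J)$ has mean at most $2J$ by Lemma \ref{split}. So with probability at least $1/2$ it does not exceed $4J$. In that case \eqref{low} gives $h(B_J)\geq\frac14\log M\geq3$, and the assertion follows.
\end{proof}

\section{The case of a point in a fixed set $\Theta(B_r)$}\label{s4}

The point $\theta$ at which $|P|$ is largest depends on the whole history, so we cannot use martingale cancellation in $\sum P_j(\theta)$ directly. We write $\theta=z-x$, where $x$ is an independent sum of $s$ points distributed like $\theta$. Then $z$ carries little information about the history, and the characters at $x$ lie near a space of small dimension. On most short stretches of time these two facts separate the variables, and martingale cancellation becomes available.

For a positive semidefinite operator $G$ on a finite-dimensional Hilbert space let $S(G):=-\tr(G\log G)$. If $\tr G\leq1$ and the dimension is at most $R$, then $0\leq S(G)\leq\log R+1$. The following is a standard form of Klein's inequality.

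\begin{oldlemma}\label{klein} If $G$ is a random positive semidefinite operator taking finitely many values and $\overline G=\E G$, then
$$\E\big\|G^{1/2}-\overline G^{1/2}\big\|_{HS}^2\leq S(\overline G)-\E S(G).$$
In particular, $\E\|\sqrt\lambda-\sqrt{\E\lambda}\|_{\ell^2}^2\leq H(\E\lambda)-\E H(\lambda)$ for a random probability vector $\lambda$.
\end{oldlemma}

\begin{proof} Let $u_i$ and $v_k$ be orthonormal eigenbases of $G$ and $\overline G$, with eigenvalues $a_i$ and $b_k$. The right side is the expectation of
$$\tr\big(G\log G-G\log\overline G-G+\overline G\big)=\sum_{i,k}|\langle u_i,v_k\rangle|^2\Big(a_i\log\frac{a_i}{b_k}-a_i+b_k\Big).$$
Here the terms with $b_k=0$ vanish, since $\ker\overline G\subset\ker G$. The bracket is at least $(\sqrt{a_i}-\sqrt{b_k})^2$, and the corresponding sum is $\|G^{1/2}-\overline G^{1/2}\|_{HS}^2$.
\end{proof}

\begin{lemma}\label{main} Let $0\leq r<J$. Let $\zeta\in\mathbb{C}$ and $\theta\in\Gamma$ be functions of the history at time $J$, with $|\zeta|\leq1$ and $\theta\in\Theta(B_r)$. Then
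$$\bigg|\E\sum_{j=r}^{J-1}\zeta P_j(\theta)\bigg|\ll\delta^2J.$$
\end{lemma}

\begin{proof} We condition throughout on a history at time $r$. Let $\nu$ be the law of $\theta$, and let $\rho$ be its $s$-fold convolution. Let $x$ have law $\rho$ and be independent of everything else, and put $z:=x+\theta$.

Denote by $\lambda_j$ the law of $z$ given $\F_j$. This is a martingale, and $H(\lambda_j)\geq H(\rho)$. By Lemma \ref{KV}, the increments of the entropy of the convolution powers of $\nu$ are nonincreasing. Hence
\begin{align}\label{info}
H(\lambda_r)-H(\rho)\leq\frac{\log Q}s\leq2L^{2/3}.
\end{align}

Apply Lemma \ref{rank} to $B_r$ and $\nu$, and let $W$ be the complex conjugate of the space obtained there. Let $\psi_n$ be the orthogonal projection of the function $x\mapsto e(-nx)$ onto $W$. Put
$$G_j:=\sum_n\sigma_j(n)\langle\,\cdot\,,\psi_n\rangle\psi_n,\qquad \eta_j^2:=\sum_n\sigma_j(n)\big\|e(-n\,\cdot)-\psi_n\big\|_{L^2(\rho)}^2.$$
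By \eqref{mart}, $G_j$ is a martingale of positive semidefinite operators on $W$ with $\tr G_j\leq1$, and $\E\eta_j^2\leq12\delta^4$.

Let $m:=\lceil\delta^{-4}\rceil$, so $m\leq J$. Divide $[r,J)$ into at most $2J/m$ consecutive intervals $[a,b)$ of length at most $m$. For such an interval define
$$d_{a,b}:=\big\|\sqrt{\lambda_b}-\sqrt{\lambda_a}\big\|_{\ell^2},\qquad d'_{a,b}:=\big\|G_b^{1/2}-G_a^{1/2}\big\|_{HS}.$$
We apply Lemma \ref{klein} conditionally on $\F_a$ and sum over the intervals. The entropies telescope, and with \eqref{info} we get
\begin{align}\label{budget}
\sum_{[a,b)}\E\big(d_{a,b}^2+d_{a,b}'^{\,2}\big)\leq2L^{2/3}+\log R+1\ll\delta^{-5}L^{2/3}.
\end{align}

{\it Separation of variables.} Fix an interval $[a,b)$ and a history at time $a$. Let $u$ and $v$ be two of its continuations to time $b$. Denote the values of $\sigma_b,G_b,\lambda_b,\eta_b$ on $v$ by $\sigma_v,G_v,\lambda_v,\eta_v$, and similarly on $u$. Put
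$$X(u,v):=\E\big(\zeta\,\widehat{\sigma_v}(\theta)\mid u\big).$$
We claim that there are vectors $\alpha(u)$, $\beta(v)$ in the unit ball of $\ell^2(\Gamma;W)$ such that
\begin{align}\label{factor}
\big|X(u,v)-\langle\beta(v),\alpha(u)\rangle\big|\leq d_{a,b}(u)+d'_{a,b}(v)+\eta_v.
\end{align}

Define $T_v:L^2(\sigma_v)\to W$ by $T_v\varphi:=\sum_n\sigma_v(n)\varphi(n)\psi_n$. Then $T_vT_v^*=G_v$, so the polar decomposition gives $T_v=G_v^{1/2}U_v$ with $\|U_v\|\leq1$. For $z\in\Gamma$ let $g_{v,z}\in W$ be the image under $U_v$ of the function $n\mapsto e(nz)$. Its norm is at most $1$. Since $\widehat{\sigma_v}(\theta)=\sum_n\sigma_v(n)e(nz)e(-nx)$, we have
$$\big|\widehat{\sigma_v}(\theta)-(G_v^{1/2}g_{v,z})(x)\big|\leq\sum_n\sigma_v(n)\big|e(-nx)-\psi_n(x)\big|.$$
Given $u$, the variable $x$ still has law $\rho$. So the conditional mean of the right side is at most $\eta_v$.

For $x\in\supp\rho$ let $k_x\in W$ represent evaluation at $x$. For any self-adjoint operator $K$ on $W$,
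$$(Kg)(x)=\langle g,Kk_x\rangle,\qquad\sum_x\rho(x)\|Kk_x\|^2=\|K\|_{HS}^2.$$
Taking $K=G_v^{1/2}-G_a^{1/2}$, we see that replacing $G_v^{1/2}$ by $G_a^{1/2}$ adds an error of mean at most $d'_{a,b}(v)$. Put $\xi_x:=G_a^{1/2}k_x$, so that $\E\|\xi_x\|^2=\tr G_a\leq1$. Up to an error of at most $d'_{a,b}(v)+\eta_v$, the number $X(u,v)$ equals
\begin{align}\label{middle}
\E\big(\zeta\langle g_{v,z},\xi_x\rangle\mid u\big)=\sum_z\lambda_u(z)\big\langle g_{v,z},\E(\overline\zeta\xi_x\mid u,z)\big\rangle.
\end{align}
Define
$$\alpha(u):=\Big(\sqrt{\lambda_u(z)}\;\E(\overline\zeta\xi_x\mid u,z)\Big)_{z\in\Gamma},\qquad\beta(v):=\Big(\sqrt{\lambda_a(z)}\;g_{v,z}\Big)_{z\in\Gamma}.$$
Both have norm at most $1$. The difference between \eqref{middle} and $\langle\beta(v),\alpha(u)\rangle$ is
$$\sum_z\big(\sqrt{\lambda_u(z)}-\sqrt{\lambda_a(z)}\big)\big\langle g_{v,z},\alpha(u)(z)\big\rangle.$$
By the Cauchy--Schwarz inequality its modulus is at most $d_{a,b}(u)$. This proves \eqref{factor}.

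{\it Martingale cancellation.} We now regard $\alpha$ and $\beta$ as $\F_b$-measurable random vectors. For $a\leq j<b$ and $i=0,1$ put
$$\alpha_j^i:=\E(\alpha\mid\F_j,\varepsilon_j=i),\qquad\beta_j^i:=\E(\beta\mid\F_j,\varepsilon_j=i).$$
Given $\F_j$, let $X_j^{ii'}$ be the mean of $X(u,v)$, where $u$ and $v$ are independent continuations with $\varepsilon_j=i$ and $\varepsilon_j=i'$ respectively. By \eqref{mart} the mean of $\sigma_v$ is $\sigma_j^{i'}$. Hence
$$\E\big(\zeta P_j(\theta)\mid\F_j\big)=\tfrac12\big(X_j^{01}-X_j^{10}\big).$$
Moreover,
$$\big|\langle\beta_j^1,\alpha_j^0\rangle-\langle\beta_j^0,\alpha_j^1\rangle\big|\leq\|\alpha_j^0-\alpha_j^1\|+\|\beta_j^0-\beta_j^1\|.$$
Averaging \eqref{factor}, we obtain
$$\big|\E\,\zeta P_j(\theta)\big|\leq\tfrac12\E\|\alpha_j^0-\alpha_j^1\|+\tfrac12\E\|\beta_j^0-\beta_j^1\|+\E\big(d_{a,b}+d'_{a,b}+\eta_b\big).$$

The vectors $\frac12(-1)^{\varepsilon_j}(\alpha_j^0-\alpha_j^1)$ are the increments $\E(\alpha\mid\F_j,\varepsilon_j)-\E(\alpha\mid\F_j)$ of a martingale bounded by $1$. By orthogonality $\sum_j\E\|\alpha_j^0-\alpha_j^1\|^2\leq4$, and the same holds for $\beta$. Therefore
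$$\sum_{j=a}^{b-1}\big|\E\,\zeta P_j(\theta)\big|\leq2\sqrt m+m\,\E\big(d_{a,b}+d'_{a,b}+\eta_b\big).$$
We sum over the intervals and apply the Cauchy--Schwarz inequality with \eqref{budget}. This gives
$$\sum_{j=r}^{J-1}\big|\E\,\zeta P_j(\theta)\big|\ll\frac J{\sqrt m}+\delta^2J+\big(mJ\delta^{-5}L^{2/3}\big)^{1/2}\ll\delta^2J,$$
because $m\asymp\delta^{-4}$ and $L^{2/3}=\delta^{13}\log M\ll\delta^{13}J$.
\end{proof}

\section{Proof of Theorem 1}\label{s5}

\begin{proof}[Proof of Theorem \ref{thm1}] For each history at time $J$ choose $\theta\in\Gamma$ and $\zeta$ of modulus $1$ such that $\zeta P(\theta)=\max_\Gamma|P|$. Call a step $j<J$ {\it large} if $\theta\in\Theta(B_j)$. We always have $|P_j(\theta)|\leq1$, and $|P_j(\theta)|<2\delta$ if $j$ is not large.

Independently of the history, mark each step $j<J$ with probability $q:=(\delta J)^{-1}<1$. Let $r^*$ be the first step which is both marked and large, and put $r^*:=J$ if there is none. For each fixed history, the expected number of large steps before $r^*$ is at most $1/q$. Hence
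\begin{align}\label{before}
\E\sum_{j<r^*}|P_j(\theta)|\leq2\delta J+1/q=3\delta J.
\end{align}

Now fix the set of marked steps. For a marked $r$ put $(\zeta_r,\theta_r):=(\zeta,\theta)$ on the event $r^*=r$, and $(\zeta_r,\theta_r):=(0,0)$ otherwise. Then $\theta_r\in\Theta(B_r)$ always, and
$$\sum_{j\geq r^*}\zeta P_j(\theta)=\sum_{r\ \text{marked}}\ \sum_{j=r}^{J-1}\zeta_rP_j(\theta_r).$$
By Lemma \ref{main}, each inner sum has expectation $O(\delta^2J)$. The expected number of marked steps is $1/\delta$. Together with \eqref{before} this gives
$$\E\max_\Gamma|P|\ll\delta J.$$

Every point of the circle is within $1/(2Q)$ of $\Gamma$. Bernstein's inequality thus gives $\|P\|\leq\max_\Gamma|P|+(\pi/7)\|P\|$, so $\E\|P\|\ll\delta J$. By Markov's inequality and Lemma \ref{mass}, some history yields a Fej\'er polynomial with $\sum|c_n|\geq J/2$ and $\|P\|\ll\delta J$. Hence $F(A)\gg1/\delta$.
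\end{proof}

\section{Proof of Theorem 2}

\begin{proof}[Proof of Theorem \ref{thm2}] Let $k\geq1$, $d:=\lceil32k/\varepsilon^2\rceil$ and $D:=kd$. Identify the integers $0\leq i<2^k$ with binary words of length $k$, and denote by $i|j$ the prefix of length $j$. To every nonempty word $u$ of length at most $k$ attach an independent uniformly random vector $g_u\in\{-1,1\}^d$.

For $0\leq t<2^k$ let $Z(t)$ be the set of positions at which $t$ has the digit $0$. For $j\in Z(t)$ let $u_j(t)$ be the word $t|j$ with its last digit changed to $1$. Then $i>t$ if and only if $i|j=u_j(t)$ for some $j\in Z(t)$. Put
$$q_t(i):=d^{-2}\sum_{j\in Z(t)}\langle g_{i|j},g_{u_j(t)}\rangle^2.$$
If $i>t$, then $q_t(i)\geq1$. If $i\leq t$, the scalar products are independent sums of $d$ random signs. Each such sum $\Sigma$ satisfies $\E\exp(\Sigma^2/(4d))\leq\sqrt2$. Hence
$$\mathbb{P}\big(q_t(i)>\varepsilon^2/4\big)\leq2^{k/2}e^{-d\varepsilon^2/16}\leq2^{k/2}e^{-2k}<4^{-k}.$$
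So we can fix the vectors $g_u$ with $q_t(i)\leq\varepsilon^2/4$ whenever $i\leq t$. Then for all $i$ and $t$
\begin{align}\label{gauss}
\big|e^{-2q_t(i)/\varepsilon}-\mathbf{1}_{i\leq t}\big|\leq\varepsilon/2.
\end{align}

Let $U_i:=(g_{i|1},\dots,g_{i|k})\in\{-1,1\}^D$. Let $\phi_t\in\mathbb{R}^D$ be the random vector whose $j$-th block is $\gamma_jg_{u_j(t)}/(\pi d\sqrt\varepsilon)$ for $j\in Z(t)$ and zero otherwise, where the $\gamma_j$ are independent standard Gaussian variables. Then
\begin{align}\label{char}
\E\,e(\langle U_i,\phi_t\rangle)=e^{-2q_t(i)/\varepsilon}.
\end{align}

It remains to pass from vectors to integers. Number the coordinates by $0\leq l<D$, and put
$$K:=\lceil4\pi D/\varepsilon\rceil,\qquad n_i:=(i+1)K^D+\sum_{l=0}^{D-1}U_i(l)K^l.$$
The last sum has modulus less than $K^D/2$. So the $n_i$ increase and lie in $[1,2^{k+1}K^D]$. For $\phi\in\mathbb{R}^D$ define
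$$x(\phi):=\sum_{l=0}^{D-1}\big\lfloor K\{\phi(l)\}\big\rfloor K^{-l-1}.$$
Then $K^Dx(\phi)$ is an integer, and $K^lx(\phi)$ is within $1/K$ of $\phi(l)$ modulo $1$. Therefore
$$\big|e(n_ix(\phi))-e(\langle U_i,\phi\rangle)\big|\leq2\pi D/K\leq\varepsilon/2.$$
Together with \eqref{gauss} and \eqref{char} this gives $|\E\,e(n_ix(\phi_t))-\mathbf{1}_{i\leq t}|\leq\varepsilon$.

Let $A:=\{n_i\}$, and let $P$ be any polynomial with spectrum in $A$. The function $x\mapsto\E P(x+x(\phi_t))$ has norm at most $\|P\|$. It differs from the partial sum over $i\leq t$ by at most $\varepsilon\sum|c_n|$. This proves \eqref{stable}. For a Fej\'er polynomial we conclude that
$$\sum|c_n|=P(0)-2\sum_{n<t}c_n\leq3\|P\|+2\varepsilon\sum|c_n|,$$
so $F(A)\leq3/(1-2\varepsilon)$.

Finally, $|A|=2^k$ and $\log(2^{k+1}K^D)\leq C(\varepsilon)k^2\log(k+1)$. Taking the largest $k$ for which the right side is at most $\log N$ completes the proof.
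\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}] (a) By Theorem \ref{thm1}, the numbers $F(\{n_j:k/2<j\leq k\})$ are unbounded in $k$. So there are Fej\'er polynomials $P^{(i)}$ with successive disjoint spectra in $\Lambda$ such that $\|P^{(i)}\|\leq2^{-i}$ and the moduli of the coefficients of $P^{(i)}$ sum to at least $i$.

The function $\sum_iP^{(i)}$ is continuous. The negative coefficients of $P^{(i)}$ form a consecutive block of its Fourier series, and their sum is at most $-(i-1)/2$. Hence the partial sums at $0$ are unbounded.

(b) Take $\varepsilon=1/8$ in the construction above. After a translation we obtain sets $A_k\subset(N_k,2N_k]$ with $|A_k|=2^k$ and $F(A_k)\leq4$. We can arrange that $N_{k+1}\geq4N_k$ and $\log N_k\ll k^2\log(k+1)$. Their union $\Lambda$ has the required growth.

Let $V_k$ be the de la Vall\'ee Poussin operator whose multiplier equals $1$ for $|n|\leq2N_k$ and vanishes for $|n|\geq4N_k$, and put $V_0:=0$. These operators have norm at most $3$. Given a Fej\'er polynomial $P$ with spectrum in $\Lambda$, choose $k$ so that the blocks before $A_k$ lie to the left of $t$ and the blocks after $A_k$ lie to the right of $t$. Then
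$$\sum|c_n|\leq|V_{k-1}P(0)|+4\|V_kP-V_{k-1}P\|+|P(0)-V_kP(0)|\leq31\|P\|.\qedhere$$
\end{proof}

\end{document}
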